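\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\oG}{\overline{G}}
\newcommand{\tv}{\tilde v}
\newcommand{\hA}{\widehat{A}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Unique maximal amenable extensions]{Unique maximal amenable extensions in von Neumann algebras of hyperbolic groups}
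\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a hyperbolic group. To every diffuse abelian subalgebra $A\subset LG$ we attach an amenable subalgebra which contains each type I subalgebra having diffuse intersection with $A'$. If $A$ is generated by a self-adjoint element of $\C G$ with absolutely continuous spectrum, the type I assumption can be replaced by amenability. This proves two cases of the Peterson--Thom conjecture for hyperbolic groups, and extends the known maximal amenability and absorption theorems beyond subalgebras coming from subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Since Connes \cite{Co76} identified amenability with hyperfiniteness, the amenable subalgebras of a II$_1$ factor have been its best understood pieces. By Zorn's lemma, each of them lies in a maximal one. It is much harder to say what this maximal extension is, or whether it is unique.

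Popa \cite{Po83} gave the first explicit example, the generator subalgebra of a free group factor. The radial subalgebra was treated in \cite{CFRW10}. Boutonnet and Carderi \cite{BC17} proved that $LH$ is maximal amenable in $LG$ when $G$ is hyperbolic and $H<G$ is an infinite maximal amenable subgroup. Peterson and Thom \cite{PT11} conjectured that in a free group factor every diffuse amenable subalgebra has a unique maximal amenable extension. After partial results such as \cite{Ho15,We16}, this was settled by random matrix methods \cite{Ha22,BeC22,BoC23}; see also \cite{HJK25}.

The same uniqueness is conjectured for all hyperbolic groups \cite{ACFI26}. To our knowledge, the best result in this generality is due to Ariza Mej\'ia, Chifan, Fern\'andez Quero and Ioana \cite{ACFI26}: for $H<G$ as above, an amenable subalgebra having diffuse intersection with $LH$ is contained in $LH$. Their theorem applies to all hyperbolically embedded subgroups, but it always starts from a subgroup. Our first result replaces the subgroup by an element of the group ring. Spectral measures are taken with respect to the trace.

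\begin{thma}
Let $G$ be a hyperbolic group and let $a\in\C G$ be a self-adjoint element with absolutely continuous spectral measure. Then there is an amenable subalgebra $P\subset LG$ which contains every amenable subalgebra $Q\subset LG$ such that $Q\cap\{a\}'$ is diffuse.

In particular, every diffuse subalgebra commuting with $a$ lies in a unique maximal amenable subalgebra, namely $P$.
\end{thma}

The choice $a=u_h+u_h^*$, with $h\in G$ of infinite order, gives back the two theorems on $LH$ just quoted (Remark \ref{rem:LH}). The algebra $P$ comes from a construction that requires no assumption on the abelian algebra.

\begin{thmb}
Let $G$ be a hyperbolic group. One can attach to every diffuse abelian subalgebra $A\subset LG$ an amenable subalgebra $\hA\subset LG$ in such a way that:
\begin{enumerate}
\item $\hA_1=\hA_2$ whenever $A_1$ and $A_2$ commute;
\item $\hA$ contains every unitary $w\in LG$ such that $wAw^*\cap A'$ is diffuse;
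\item $\hA$ contains every type I subalgebra $Q\subset LG$ such that $Q\cap A'$ is diffuse.
\end{enumerate}
\end{thmb}

The conjecture amounts to saying that two amenable subalgebras with diffuse intersection generate an amenable algebra. Theorem B proves this for all subalgebras of type I.

\begin{corc}
Let $G$ be a hyperbolic group and let $Q_1,\dots,Q_n\subset LG$ be type I subalgebras such that each $Q_i\cap Q_{i+1}$ is diffuse. Then $Q_1\vee\dots\vee Q_n$ is amenable.
\end{corc}

The construction also gives a proof of the strong solidity of $LG$ \cite{CS13} that does not use weak amenability (Remark \ref{rem:ss}).

To absorb subalgebras of type II we need a growth condition. Let $P_r$ be the projection of $\ell^2G$ onto the functions supported in the ball of radius $r$. We say that a unitary $u\in LG$ has \emph{linear propagation} if for every $\delta>0$ there is $C$ such that $\|u^n-P_{Cn}u^n\|_2\le\delta$ for all $n\ge1$.

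\begin{thmd}
Let $G$ be a hyperbolic group and let $u\in LG$ be a unitary with linear propagation and absolutely continuous spectral measure. Put $A=\{u\}''$. Then $\hA$ contains every amenable subalgebra $Q\subset LG$ such that $Q\cap A'$ is diffuse.
\end{thmd}

Theorem A is a special case. Example \ref{ex} gives, in every non-elementary hyperbolic group, many such unitaries, whose Fourier support need not lie in a proper subgroup. We do not prove the whole conjecture. It would follow if the conclusion of Theorem D held for every diffuse abelian $A$, and only algebras $Q$ with a type II summand remain to be treated.

Like those of \cite{Po83,BC17}, our proofs analyse central sequences. We let $C(\partial G)\rtimes G$ act on them. A weakly null sequence of unitaries of $A$ and its adjoint then have support projections, which play the role of attracting and repelling points. We show that the join of these two projections is finite and does not depend on the sequence, and we define $\hA$ as its stabilizer. This is an analogue of the fact that an infinite amenable subgroup preserves a set of at most two boundary points. The same bound appears in the duplicity conjecture of Kuhn and Steger, see \cite{HKS19}. Theorem D rests on a count: a geodesic ray has linear growth, and the powers of $u$ use up so much of it that no room is left for a type II algebra.

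The use of boundary crossed products for maximal amenability goes back to \cite{BC15}, and their normal representations are studied in \cite{DKP23}. Lemma \ref{lem:L4} is Cotlar's argument, in the form given to it by Mei and Ricard \cite{MR17}; see \cite{GPX22,Me24} for related results.

\subsection*{Organization of the article}
Section 2 collects facts on hyperbolic groups and sets up the boundary action. Section 3 proves the main technical result, on central vectors. Theorem B and Corollary C are deduced in Section 4, and Theorems D and A in Section 5.

\section{Preliminaries}

Throughout, $G$ is an infinite hyperbolic group and $M=LG$, with trace $\tau$ and canonical unitaries $u_g$. We write $x=\sum x_gu_g$ for Fourier expansions. Subalgebras are unital von Neumann subalgebras, and inner products are linear in the first variable.

\subsection{Hyperbolic groups and their boundary}

Fix a word length $|\cdot|$ and put $(x|y)=\frac12(|x|+|y|-|x^{-1}y|)$. Let $\oG=G\cup\partial G$ be the Gromov compactification. Given $\varepsilon>0$, call $\phi\in C(\oG)$ \emph{Lipschitz} if $|\phi(x)-\phi(y)|\le Ce^{-\varepsilon(x|y)}$ for some $C$ and all $x,y\in G$. We use three standard facts.

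\begin{itemize}
\item[(H1)] For $\varepsilon$ small enough, which we fix, the Lipschitz functions are dense in $C(\oG)$ \cite[Section 5]{Va05}. In particular $\phi(hg)-\phi(h)\to0$ as $h\to\infty$, for all $\phi\in C(\oG)$ and $g\in G$.
\item[(H2)] There are $C,d$ such that $\|x\|\le C(1+k)^d\|x\|_2$ for every $x\in\C G$ supported on the sphere of radius $k$ \cite{dlH88}.
\item[(H3)] The action $G\curvearrowright\partial G$ is amenable. So the full crossed product $B=C(\partial G)\rtimes G$ equals the reduced one and is nuclear \cite[Chapters 4 and 5]{BO08}.
\end{itemize}

\begin{lem}\label{lem:geo}
Let $\phi,\psi\in C(\oG)$.
\begin{enumerate}
\item If $\phi,\psi$ are Lipschitz, the functions
\[\kappa_g(x)=(\phi(x)-\phi(g))(\psi(g^{-1}x)-\psi(g^{-1}))\]
satisfy $\|\kappa_g\|_\infty\le Ce^{-\varepsilon|g|}$ for some $C$ and all $g\in G$.
\item If $\phi,\psi$ have disjoint supports, there is $C$ such that
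\[\sum_{|g|\le r}|\phi(g\xi)\psi(g)|^2\le C(r+1)\qquad(\xi\in\partial G,\ r\ge0).\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from $(x|g)+(g^{-1}x|g^{-1})=|g|$ for $x\in G$, and from continuity.

For (2), by compactness there is $R$ such that every geodesic ray from the support of $\psi$ to the support of $\phi$ meets the ball of radius $R$. Fix a ray $\gamma$ from $1$ to $\xi$. If the term indexed by $g$ is non-zero, then $g\gamma$ meets this ball, so $g^{-1}$ is within distance $R$ of $\gamma$. There are $O(r+1)$ such elements with $|g|\le r$.
\end{proof}

\subsection{Boundary actions on the ultrapower}

For $\phi\in C(\oG)$, let $m_\phi$ and $m'_\phi$ be the operators on $\ell^2G=L^2(M)$ that multiply the coefficient at $g$ by $\phi(g)$ and by $\phi(g^{-1})$ respectively.

\begin{lem}\label{lem:L4}
If $\phi$ is Lipschitz, there is $C$ such that $\|m_\phi x\|_4\le C\|x\|_4$ for all $x\in\C G$.
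\end{lem}
\begin{proof}
Put $y=m_\phi x$, and define $\kappa_k$ with $\psi=\bar\phi$. Expanding $\kappa_k$ gives
\[(yy^*)_k=\phi(k)(xy^*)_k+\overline{\phi(k^{-1})}(yx^*)_k-\phi(k)\overline{\phi(k^{-1})}(xx^*)_k+r_k,\]
where $r_k=\sum_g\kappa_k(g)x_g\overline{x_{k^{-1}g}}$. With $\xi=(|x_g|)_g$ we have $|r_k|\le Ce^{-\varepsilon|k|}\langle u_k\xi,\xi\rangle$. By (H2) and duality, the $\ell^2$-norm of $k\mapsto\langle u_k\xi,\xi\rangle$ on the sphere of radius $j$ is at most $C(1+j)^d\|x\|_2^2$. Hence $\|r\|_2\le C'\|x\|_2^2$, and
\[\|y\|_4^2=\|yy^*\|_2\le2\|\phi\|_\infty\|x\|_4\|y\|_4+(\|\phi\|_\infty^2+C')\|x\|_4^2.\qedhere\]
\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb N$. Put $\cH_0=M^\omega\ominus M$ and let $\cH$ be its closure in the Hilbert space ultrapower $(\ell^2G)^\omega$. This is a normal $M$-bimodule. By Kaplansky's theorem, each element of $\cH_0$ is represented by a bounded sequence in $\C G$ that tends weakly to $0$ along $\omega$.

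By truncation, a weakly null sequence bounded in $L^4(M)$ defines a vector of $\cH$. So Lemma \ref{lem:L4} and (H1) show that $\phi\xi:=(m_\phi\xi_n)_n$ belongs to $\cH$ for all $\xi\in\cH$ and $\phi\in C(\oG)$. This vector only depends on $\phi|_{\partial G}$, since compact operators vanish on $\cH$. Together with left multiplication by $G$, we obtain a representation of $B$ on $\cH$. Let $\cB$ be the von Neumann algebra it generates. Then $M\subset\cB$, and $\cB$ is injective by (H3).

Define a right action by $\xi b=(b^*\xi^*)^*$, so that $\xi\psi=(m'_\psi\xi_n)_n$. By (H1), the left and right actions commute on generators. Thus $\cH$ is a normal $\cB$-bimodule.

For $\xi\in\cH$, let $l(\xi)$ be the smallest projection of $\cB$ that fixes $\xi$ on the left. Then $b\xi=0$ if and only if $b\,l(\xi)=0$, and
\begin{equation}\label{eq:equiv}
l(w\xi w^*)=w\,l(\xi)\,w^*\qquad(w\in\mathcal U(M)).
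\end{equation}

The next lemma is the form in which we use north--south dynamics.

\begin{lem}\label{lem:R}
Let $\phi,\psi$ be Lipschitz. For $y\in\C G$ put
\[R(y)=\phi\,y\,\psi-(m_\phi y)\,\psi-\phi\,(m'_\psi y)+m_\phi m'_\psi y,\]
where the products are taken in $B$. If a sequence $(y_n)_n$ in $\C G$ represents an element of $\cH_0$, then $\lim_\omega\|R(y_n)\|=0$.
\end{lem}
\begin{proof}
We have $R(y)=\sum_gy_g\kappa_gu_g$. In a reduced crossed product, $\|\sum a_gu_g\|\le\|\sum\|a_g\|u_g\|$. So Lemma \ref{lem:geo}(1) and (H2) give
\[\|R(y)\|\le C\sum_k(1+k)^de^{-\varepsilon k}\Big(\sum_{|g|=k}|y_g|^2\Big)^{1/2},\]
and the claim follows.
\end{proof}

\subsection{Boundary modules}\label{sec:modules}

Put $\cM=M\,\bar\otimes\,B(\ell^2)$, with its trace $\Tr$, and $\bB=\cB\,\bar\otimes\,B(\ell^2)\supset\cM$. Let $\bH$ be the space of square summable matrices with entries in $\cH$. It is a $\bB$-bimodule with an adjoint operation, and an $\cM$-subbimodule of $L^2(\cM)^\omega$. Denote the matrix units by $f_{ij}$ and put $p=f_{11}$. We identify $M$, $\cB$ and $\cH$ with the corners cut out by $p$.

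A \emph{boundary module} is a separable Hilbert space $\cK$ with a normal unital representation $\pi$ of $\cB$. As a left $M$-module, $\cK=pL^2(\cM)1_N$ for some projection $1_N\in\cM$. The commutant of $M$ is $N=1_N\cM1_N$, acting on the right. We denote by $D\subset N$ the commutant of $\pi(\cB)$.

The vectors of $p\cM1_N$ are called \emph{bounded}. For $y\in\cH_0$ and $\eta\in\cK$, the vector $y\eta=(y_n\eta)_n$ lies in $p\bH1_N$ and has norm at most $\|y\|_\infty\|\eta\|$. If $\eta$ is bounded, this is the bimodule product, which is defined for all $y\in\cH$.

The representation $\pi$ extends to a representation of $\bB$ on $\bK=\ell^2\otimes\cK=L^2(\cM)1_N$. It restricts to left multiplication on $\cM$, and its commutant is the right action of $D$. Let $L^2(D)\subset\bK$ be the closure of $D\cap L^2(N)$, which may be zero. It is a right $D$-submodule. Hence there is a unique projection $\e\in\bB$, below the central support of $\pi$, such that $\pi(\e)$ is the projection onto $L^2(D)$. We have $\e\le1_N$, and we put $\e^\perp=1_N-\e$.

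When $\Tr(1_N)<\infty$, let $E:N\to D$ be the trace preserving expectation. Then $\pi(\e)$ is the Jones projection. Since $\pi$ is faithful below its central support,
\begin{equation}\label{eq:jones}
\e\in D',\qquad \e t\e=E(t)\e\quad(t\in N),\qquad \e\bB\e=D\e.
\end{equation}

\begin{lem}\label{lem:balanced}
Let $\Theta\in p\bH1_N$. Assume that $\langle y\,\pi(\psi)\eta,\Theta\rangle=\langle(y\psi)\eta,\Theta\rangle$ for all $y\in\cH_0$, all bounded $\eta\in\cK$ and all real Lipschitz $\psi$. Then $\Theta\e=\Theta$.
\end{lem}
\begin{proof}
For bounded $\eta$, put $X\eta=\eta\Theta^*\in\cH$. For $y\in\cH_0$, define $Yy\in\cK$ by $\langle\eta,Yy\rangle=\langle y^*\eta,\Theta\rangle$, $\eta\in\cK$. Both maps are $M$-linear, and $\langle X\eta,y\rangle=\langle\eta,Yy\rangle$ for bounded $\eta$. So the closures $\mathcal G$ of $\{(\eta,X\eta)\}$ and $\mathcal G'$ of $\{(-Yy,y)\}$ are orthogonal $M$-submodules of $\cK\oplus\cH$, and $X$ is closable.

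We claim that $\mathcal G^\perp=\mathcal G'$. Otherwise there is a non-zero $(\eta,\xi)$ orthogonal to both. Multiplying by a spectral projection of $\eta\eta^*$, we may take $\eta$ bounded. Orthogonality to $\mathcal G'$ then gives $\xi=X\eta$. So $(\eta,\xi)\in\mathcal G$, which is absurd.

The hypothesis says that $\langle\pi(\psi)\eta,Yy\rangle=\langle\psi X\eta,y\rangle$. Thus $\psi\mathcal G\perp\mathcal G'$, and $\mathcal G$ is invariant under $\cB$. It follows that the polar decomposition of $\overline X$ has the form $\eta\mapsto V(\eta k)$, where $V:\cK\to\cH$ is a $\cB$-linear partial isometry and $k\ge0$ is affiliated with $D$. With $\eta_j=f_{1j}1_N$ we get
\[\Tr(k^2)=\sum_j\|\eta_j\Theta^*\|^2=\|\Theta\|^2<\infty.\]
So $k\in L^2(D)$ and $\Theta^*=\sum_jf_{j1}X\eta_j=(1\otimes V)k$. As $1\otimes V$ is $\bB$-linear and $\pi(\e)k=k$, we conclude that $\e\Theta^*=\Theta^*$.
\end{proof}

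\section{Central vectors in boundary modules}

Let $A\subset M$ be a diffuse abelian subalgebra. An \emph{escaping unitary} of $A$ is an element $v=(v_n)_n\in\cH_0$ with $v_n\in\mathcal U(A)$. Such elements exist because $A$ is diffuse.

A \emph{pointed $A$-module} is a boundary module $\cK$, together with a normal unital $*$-homomorphism $\theta:A\to D$ and a bounded vector $\zeta$, cyclic for $\cB$, such that $a\zeta=\zeta\theta(a)$ for all $a\in A$. We put $N_A=N\cap\theta(A)'$ and $D_A=D\cap\theta(A)'$. Note that $\zeta$ is separating for $D$ and that $\zeta^*\zeta\in N_A$. If $k\in D_A$ is a projection, then $(\cK k,\zeta k)$ is again a pointed $A$-module.

\begin{thm}\label{thm:two}
Let $(\cK,\theta,\zeta)$ be a pointed $A$-module and $v$ an escaping unitary of $A$. Then $\Tr(1_N)\le2$, and $\pi(l(v)\vee l(v^*))\zeta=\zeta$.
\end{thm}

For $\eta\in\cK$, denote by $\eta\tv$ the orthogonal projection of $(\eta\theta(v_n))_n$ onto $p\bH$. This defines an $M$-linear contraction $\cK\to p\bH1_N$. If $\Tr(1_N)<\infty$, then $\tv=(\theta(v_n))_n$ is itself a vector of $1_N\bH1_N$. In that case no projection is needed, and $\eta\mapsto\eta\tv$ is isometric.

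\begin{lem}\label{lem:V}
The map $V:\cK\to p\bH$ given by $V\eta=(\eta\tv)\e^\perp$ is $\cB$-linear.
\end{lem}
\begin{proof}
Let $\phi,\psi$ be real Lipschitz functions, let $\eta,\eta_1\in\cK$ be bounded, and represent $y\in\cH_0$ by a bounded sequence in $\C G$. Since $\theta(v_n)$ commutes with $\pi(\phi)$, we have
\begin{align*}
\lim_\omega\langle\pi(\phi)y_n\pi(\psi)\eta,\eta_1\theta(v_n)\rangle&=\langle y\,\pi(\psi)\eta,(\pi(\phi)\eta_1)\tv\rangle,\\
\lim_\omega\langle(m_\phi y_n)\pi(\psi)\eta,\eta_1\theta(v_n)\rangle&=\langle y\,\pi(\psi)\eta,\phi(\eta_1\tv)\rangle,\\
\lim_\omega\langle\pi(\phi)(m'_\psi y_n)\eta,\eta_1\theta(v_n)\rangle&=\langle(y\psi)\eta,(\pi(\phi)\eta_1)\tv\rangle,\\
\lim_\omega\langle(m_\phi m'_\psi y_n)\eta,\eta_1\theta(v_n)\rangle&=\langle(y\psi)\eta,\phi(\eta_1\tv)\rangle.
\end{align*}
Only the second line needs a comment. It is clear if $\pi(\psi)\eta$ is replaced by a bounded vector $\eta'$. Both sides are continuous in $\eta'\in\cK$, the left one being at most $\sup_n\|m_\phi y_n\|_2\,\|\eta_1\|_\infty\|\eta'\|$ in modulus.

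By Lemma \ref{lem:R}, $\lim_\omega\langle\pi(R(y_n))\eta,\eta_1\theta(v_n)\rangle=0$. Therefore
\[\Theta=(\pi(\phi)\eta_1)\tv-\phi(\eta_1\tv)\]
satisfies the hypothesis of Lemma \ref{lem:balanced}. So $\Theta\e^\perp=0$, that is, $V\pi(\phi)\eta_1=\phi V\eta_1$. We conclude by $M$-linearity, density and normality.
\end{proof}

When $\Tr(1_N)<\infty$, we have $\langle t\tv,\tv\rangle=\Tr(t)$ for $t\in N$. So there is $h_v\in N$, with $0\le h_v\le1_N$, such that
\[\Tr(th_v)=\langle t\tv\e,\tv\e\rangle\qquad(t\in N).\]
Observe also that $\tv$ commutes with $N_A$, which contains $\theta(A)$.

\begin{lem}\label{lem:finite}
Assume that $\Tr(1_N)<\infty$.
\begin{enumerate}
\item We have $\e^\perp\tv\e^\perp=0$.
\item We have $h_v\in D_A$ and $h:=h_v+h_{v^*}\ge1_N$.
\item If $x,x'\in N_A$ and $E(x)=E(x')=0$, then $xx'^*\in D$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\tv\e^\perp=(1\otimes V)(1_N)$. The map $1\otimes V$ is $\bB$-linear by Lemma \ref{lem:V}, and $\pi(\e)$ fixes the vector $1_N$.

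(2) The vector $\xi=\tv\e^\perp$ satisfies $\e\xi=\xi$. By \eqref{eq:jones}, $\Tr(t(1_N-h_v))=\langle t\xi,\xi\rangle$ is unchanged when $t$ is replaced by $E(t)$. Hence $h_v\in D$. As $\theta(A)$ commutes with $\tv\e$, it commutes with $h_v$.

Let $k\in D_A$ be a projection and put $\xi'=k\tv=\tv k$. Then $\Tr(kh_v)=\|\xi'\e\|^2$ and $\Tr(kh_{v^*})=\|\e\xi'\|^2$. By (1), $\e^\perp\xi'\e^\perp=0$. Since left and right multiplication by $\e$ commute,
\[\Tr(k)=\|\xi'\|^2\le\|\xi'\e\|^2+\|\e\xi'\|^2=\Tr(kh).\]
This holds for all spectral projections $k$ of $h$, so $h\ge1_N$.

(3) By (1) and \eqref{eq:jones},
\[\e^\perp x\tv\e=\e^\perp\tv x\e=\e^\perp\tv\,\e x\e=0,\]
and likewise for $x'$. Thus $\Tr(t\,xh_vx'^*)=\langle t\,x\tv\e,x'\tv\e\rangle$ is unchanged when $t$ is replaced by $E(t)$. So $xh_vx'^*\in D$. Adding the same statement for $v^*$ gives $xhx'^*\in D$. Now replace $x$ by $xh^{-1}$.
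\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
{\sc Step 1.} If $\Tr(1_N)<\infty$, then $\Tr(1_N)\le2$.

By Lemma \ref{lem:finite}(3), $\alpha=2E-\mathrm{id}$ is a trace preserving automorphism of $N_A$ of order at most two, with fixed point algebra $D_A$. The support $p_\zeta\in N_A$ of $\zeta^*\zeta$ has trace at most $1$. The projection $p_\zeta\vee\alpha(p_\zeta)$ lies in $D$ and fixes $\zeta$, so it equals $1_N$.

{\sc Step 2.} If $\cK\ne0$, then $D_A$ contains a non-zero projection of finite trace.

Let $z_0$ be the join of the projections of finite trace in $D$. It is central in $D$. Suppose that $z_0=0$. Then $\e=0$, and by Lemma \ref{lem:V} the map
\[\cK\to\cH,\qquad\eta\mapsto(\eta\tv)\zeta^*=(\eta\zeta^*)v\]
is $\cB$-linear. The square of its absolute value is right multiplication by $\zeta^*\zeta$. So $\zeta^*\zeta$ is a non-zero positive element of $D$ with finite trace, a contradiction.

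Hence $z_0\neq0$. The trace is semifinite on $Dz_0$, so there is a trace preserving expectation $z_0Nz_0\to Dz_0$. It sends $z_0\zeta^*\zeta z_0\ne0$ to a non-zero positive element of $D_A$ with finite trace. Take a spectral projection of this element.

{\sc Step 3.} We have $\Tr(1_N)\le2$.

Step 2 applies to each $\cK k$ with $0\neq k\in D_A$ a projection. By a maximality argument, $1_N$ is a sum of projections of finite trace in $D_A$. By Step 1, each finite partial sum has trace at most $2$.

{\sc Step 4.} If $b\in\cB$ and $bv=bv^*=0$, then $\pi(b)\zeta=0$.

Let $c\in\bB$ and write $\e c^*c\e=k\e$ with $k\in D_+$. Then
\[\|c\e\tv\|^2\le\langle k\tv,\tv\rangle=\Tr(k)=\|\pi(c)1_N\|^2.\]
So $W(\pi(c)1_N)=c\e\tv$ defines a $\bB$-linear contraction $W:\bK\to\bH$. The vector $W^*\tv$ lies in $L^2(N)$, and $\langle t,W^*\tv\rangle=\langle t\e\tv,\tv\rangle$ for $t\in N$. This functional is invariant under conjugation by $\mathcal U(\theta(A))$, so it is determined by its restriction to $N_A$. For $t\in N_A$,
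\[\langle t\e\tv,\tv\rangle=\langle\e\tv,\tv t^*\rangle=\langle\e\tv t,\e\tv\rangle=\langle t\tv^*\e,\tv^*\e\rangle=\Tr(th_{v^*}).\]
Therefore $W^*\tv=h_{v^*}$.

Now take $c=b\zeta\in\bB$. We have $c\tv=(bv)\zeta=0$, and hence
\[(\pi(b)\zeta)h_{v^*}=\pi(c)h_{v^*}=W^*(c\tv)=0.\]
In the same way $(\pi(b)\zeta)h_v=0$. Since $h$ is invertible, $\pi(b)\zeta=0$. The choice $b=1-l(v)\vee l(v^*)$ ends the proof.
\end{proof}

\section{Arbitrary abelian subalgebras: proof of Theorem B}

Let $A\subset M$ be diffuse and abelian. If $x_1,\dots,x_m\in\cH_0$ commute with $A$, then $\zeta=(x_1,\dots,x_m)\in\cH^{\oplus m}$ generates a pointed $A$-module $\overline{\cB\zeta}$, with $\theta$ given by right multiplication.

\begin{prop}\label{prop:s}
The projection $s_A=l(v)\vee l(v^*)\in\cB$ does not depend on the escaping unitary $v$ of $A$. We have $l(x)\le s_A$ for every $x\in A'\cap\cH_0$. The algebra $s_A\cB s_A$ is finite and injective, and has a faithful normal trace.
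\end{prop}
\begin{proof}
Theorem \ref{thm:two}, applied to $\zeta=x$, gives $l(x)\le l(v)\vee l(v^*)$. This applies when $x$ is another escaping unitary of $A$, and the independence follows by symmetry.

Now take $\zeta=2^{-1/2}(v,v^*)$, whose support in $\cB$ is $s_A$. Then $\pi(s_A)\cK=\overline{\zeta D}$, and $s_A\cB s_A$ acts faithfully on this space as the commutant of $D$. The vector $\zeta$ is cyclic and separating there, so $s_A\cB s_A$ is anti-isomorphic to $D$. By Theorem \ref{thm:two}, $\Tr$ is finite on $D$. Injectivity passes from $\cB$ to its corners.
\end{proof}

\begin{proof}[Proof of Theorem B]
Define
\[\hA=\{x\in M: xs_A=s_Ax\}.\]
The normal homomorphism $x\mapsto xs_A$ from $\hA$ to $s_A\cB s_A$ is injective, because $xs_A=0$ implies $xv=0$ and $v$ is unitary. By Proposition \ref{prop:s}, its image is the range of a conditional expectation on an injective algebra. So $\hA$ is amenable.

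(1) If $A_1$ and $A_2$ commute, an escaping unitary of either of them is one of $A_1\vee A_2$. Thus $s_{A_1}=s_{A_1\vee A_2}=s_{A_2}$.

(2) The diffuse abelian algebra $wAw^*\cap A'$ commutes with both $A$ and $wAw^*$. By the proof of (1) and \eqref{eq:equiv}, $s_A=s_{wAw^*}=ws_Aw^*$. In particular $A'\cap M\subset\hA$.

(3) Choose a diffuse abelian subalgebra $A_0\subset Q\cap A'$. Since $Q$ is diffuse, finite and of type I, its centre $Z$ is diffuse. Both $Z$ and $A$ commute with $A_0$. Hence $Q\subset Z'\cap M\subset\widehat Z=\hA_0=\hA$.
\end{proof}

\begin{proof}[Proof of Corollary C]
We may assume $n\ge2$, so that the centres $Z_i$ of the $Q_i$ are diffuse. Both $Z_i$ and $Z_{i+1}$ commute with a diffuse abelian subalgebra of $Q_i\cap Q_{i+1}$. So the algebras $\widehat Z_i$ all coincide, and they contain every $Q_i$.
\end{proof}

\begin{rem}\label{rem:ss}
Let $Q\subset M$ be diffuse and amenable, and put $s_Q=\bigvee\{l(x):x\in Q'\cap\cH_0\}$. This projection commutes with the normalizer of $Q$, and lies below $s_A$ for any diffuse abelian $A\subset Q$. By \cite{Co76}, $Q'\cap\cH_0$ contains a unitary. The argument used for $\hA$ then shows that the normalizer of $Q$ generates an amenable algebra. This is the strong solidity theorem of Chifan and Sinclair \cite{CS13}.
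\end{rem}

\section{Linear propagation: proofs of Theorems D and A}

\subsection{Proof of Theorem D}

Let $u$ and $A$ be as in Theorem D, and write $s=s_A$. By the Riemann--Lebesgue lemma, $u^n\to0$ weakly as $|n|\to\infty$. Let $(\cK,\theta,\zeta)$ be the pointed $A$-module used in the proof of Proposition \ref{prop:s}. Since $\|x\zeta\|=\|x\|_2$ for $x\in M$, the vector $\zeta$ is a partial isometry.

Let $z_D$ be the central projection of $D$ that cuts out its type II part. Let $z$ be the central projection of $\cB$, below the support of $\pi$, such that $\pi(z)$ is right multiplication by $z_D$. Then $(1-z)s\cB s$ is finite of type I. We put $\zeta_0=\zeta z_D$, and our aim is to show that $zs\cB s\subset\hA s$. We may assume that $z\ne0$.

We let $m_\psi$ and $P_r$ act entrywise on the space of rows $pL^2(\cM)$.

\begin{lem}\label{lem:count}
Let $\phi,\psi\in C(\oG)$ have disjoint supports. Define $T:pL^2(\cM)\to\cK$ by $T\xi=\pi(\phi)((m_\psi\xi)1_N)$. Then
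\[\lim_k\frac1{2k+1}\sum_{|n|\le k}\|T(u^n\zeta_0)\|^2=0.\]
\end{lem}
\begin{proof}
We may assume $\|\phi\|_\infty,\|\psi\|_\infty\le1$. Let $\nu_j$ be the measure on $\partial G$ defined by $\pi$ and the vector $\eta_j=f_{1j}1_N$. The masses of these measures add up to $\Tr(1_N)\le2$. Using the orthonormal basis $(u_gf_{1j})_{g,j}$ and Lemma \ref{lem:geo}(2), we get
\begin{equation}\label{eq:HS}
\|TP_r\|_{\rm HS}^2=\sum_j\int\sum_{|g|\le r}|\phi(g\xi)\psi(g)|^2\,d\nu_j(\xi)\le C_1(r+1).
\end{equation}
The left action of $\psi$ on $\bH$ commutes with the right action of $\cM$, and $\pi(\phi)$ commutes with $D$. Applying this to arbitrary subsequences of $(u^n)_n$, we see that
\begin{equation}\label{eq:comm}
\lim_{|n|\to\infty}\|T(u^n\eta w)-T(u^n\eta)w\|=0\qquad(\eta\in\cK,\ w\in D).
\end{equation}

Fix $m\ge2$. Choose a maximal abelian subalgebra $\mathcal C$ of $Dz_D$ containing $\theta(A)z_D$ and $E(\zeta^*\zeta)z_D$. As $Dz_D$ is of type II$_1$, the algebra $\mathcal C$ contains $m$ equivalent projections with sum $z_D$ \cite[Section 3]{Ka84}. Let $w$ be a unitary of $Dz_D$ that permutes them cyclically. Then $\Tr(cw^i)=0$ for $c\in\mathcal C$ and $0<|i|<m$. So for $a,a'\in A$ and distinct $i,j\in\{0,\dots,m-1\}$,
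\[\langle a\zeta_0w^i,a'\zeta_0w^j\rangle=\Tr\big(E(\zeta^*\zeta)\theta(a'^*a)w^{i-j}\big)=0.\]

Let $\chi\in A$ be a spectral projection on which the density of the spectral measure of $u$ is at most $K$. Then $\|\sum c_nu^n\chi\|_2^2\le K\sum|c_n|^2$. Hence the vectors $\xi_{n,i}=u^n\chi\zeta_0w^i$, for $n\in\mathbb Z$ and $0\le i<m$, form a Bessel family with bound $K$. It follows that
\begin{equation}\label{eq:bessel}
\sum_{n,i}\|TP_r\xi_{n,i}\|^2\le K\|TP_r\|_{\rm HS}^2.
\end{equation}

Let $\delta>0$, and let $C\ge1$ be given by linear propagation. By Kaplansky's theorem, each $\chi\zeta_0w^i$ is within $\delta$, in $\|\cdot\|_2$, of a contractive row with finitely many non-zero entries, all in $\C G$. Therefore, for $k$ large enough, $\|(1-P_{2Ck})\xi_{n,i}\|\le2\delta$ for all $|n|\le k$ and all $i$. With \eqref{eq:HS} and \eqref{eq:bessel}, this gives
\[\sum_{i}\sum_{|n|\le k}\|T\xi_{n,i}\|^2\le2KC_1(2Ck+1)+8\delta^2m(2k+1).\]
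By \eqref{eq:comm}, applied to $w^i$ and to $z_D$, we have $\|T\xi_{n,i}\|-\|T(u^n\chi\zeta_0)\|\to0$ as $|n|\to\infty$. Hence
\[\limsup_k\frac1{2k+1}\sum_{|n|\le k}\|T(u^n\chi\zeta_0)\|^2\le\frac{2KC_1C}{m}+8\delta^2.\]
The constants $K,C_1,C$ do not depend on $m$. Let $m\to\infty$, then $\delta\to0$. Finally let $\chi$ increase to $1$, which is possible by absolute continuity.
\end{proof}

\begin{prop}\label{prop:II}
We have $zs\cB s\subset\hA s$.
\end{prop}
\begin{proof}
{\sc Step 1.} There is an escaping unitary $v$ of $A$ such that
\begin{equation}\label{eq:same}
(\pi(b)\zeta_0)\tv=(bv)\zeta_0\quad\text{and}\quad(\pi(b)\zeta_0)\tv^*=(bv^*)\zeta_0\qquad(b\in\cB).
\end{equation}

The set of pairs $(\phi,\psi)$ with disjoint supports is separable. So Lemma \ref{lem:count} provides $n_j\to\infty$ such that $T(u^{\pm n_j}\zeta_0)\to0$ for all these pairs. Put $v=(u^{n_j})_j$ and $\xi=v\zeta_0\in p\bH1_N\subset\cK^\omega$.

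Let $F$ be the spectral measure on $\partial G$ of the diagonal representation $\pi^\omega$ on $\cK^\omega$. Let $F'$ be that of the left action on $p\bH1_N$. We have $\pi^\omega(\phi)(\psi\xi)=0$ whenever $\phi,\psi$ have disjoint supports. So $F(S)F'(S')\xi=0$ for disjoint closed sets $S,S'$, and by inner regularity for disjoint Borel sets. Thus
\[F(S)\xi=F(S)F'(S)\xi=F'(S)\xi\]
for every Borel set $S$, and $\pi^\omega(\phi)\xi=\phi\xi$. Since $u^n\zeta_0=\zeta_0\theta(u^n)$, this is the first identity of \eqref{eq:same} for $b=\phi$. It extends to $b=u_g\phi$, and then to $\cB$ by normality. The second identity is proved in the same way.

{\sc Step 2.} Let $q\in A'\cap M$ be the support of $\zeta_0\zeta_0^*$. Then $zs=qs$, and $\zeta_0$ is a partial isometry with $\zeta_0\zeta_0^*=q$ and $\zeta_0^*\zeta_0=z_D$.

By \eqref{eq:same}, $\pi(b)\zeta_0=0$ if and only if $bvq=bqv=0$. The support of $\zeta_0$ in $\cB$ is $zs$, and $q$ commutes with $l(v)$ by \eqref{eq:equiv}. So $zs=q\,l(v)$. Likewise $zs=q\,l(v^*)$. As $s=l(v)\vee l(v^*)$, we obtain $zs=qs$. Then $\zeta_0=\pi(zs)\zeta=q\zeta$ is a partial isometry with left support $q$.

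The projection $p_0=\zeta_0^*\zeta_0\le z_D$ commutes with $\tv$. By \eqref{eq:same}, $(\pi(b)\zeta_0)(1_N-p_0)\tv=0$ for all $b\in\cB$. As $\eta\mapsto\eta\tv$ is isometric and $\zeta_0$ is cyclic in $\cK z_D$, we get $p_0=z_D$.

{\sc Step 3.} Conclusion.

By Step 2, $D_0=\zeta_0D\zeta_0^*$ is a von Neumann subalgebra of $qMq$. The space $\pi(zs)\cK=\overline{\zeta_0D}$ is a copy of $L^2(Dz_D)$, on which $D_0$ acts by left multiplication. So $D_0$ commutes with $\pi(zs)$, and it induces on this space the whole commutant of $D$, which is $\pi(zs\cB s)$. Since $\pi$ is faithful on $z\cB$, the algebra $D_0$ commutes with $zs$, and $zs\cB s=D_0zs$. Finally $zs=qs$, $q\in\hA$ and $D_0\subset qMq$. Hence $D_0\subset\hA$ and $zs\cB s=D_0s$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $Q$ be amenable and let $A_0\subset Q\cap A'$ be diffuse and abelian. Then $s_{A_0}=s$. Let $q$ be the projection in the centre $Z$ of $Q$ such that $Qq$ is of type II and $Q(1-q)$ is of type I.

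The abelian algebra $A_1=A_0q\oplus Z(1-q)$ is diffuse and commutes with $A_0$. By Theorem B, $\hA=\hA_1$ contains $A_1'\cap M$. In particular it contains $q$ and $Q(1-q)$.

By \cite{Co76}, $Qq$ is the tensor product of its centre with the hyperfinite II$_1$ factor. So there is a weakly null sequence of unitaries of $Qq$ that asymptotically commutes with $Q$. It defines an element $y\in Q'\cap\cH_0$ with $yy^*=q$. The projection $l(y)$ commutes with $Q$ by \eqref{eq:equiv}, and $l(y)\le s$ by Proposition \ref{prop:s}.

The map $x\mapsto x\,l(y)(1-z)$ is a normal homomorphism from the type II algebra $Qq$ into the finite type I algebra $(1-z)s\cB s$. So it is zero. For $x\in Qq$ we thus have $x\,l(y)\in zs\cB s$. By Proposition \ref{prop:II}, $x\,l(y)=x's$ for some $x'\in\hA$. Applying both sides to $y$ gives $xy=x'y$, and therefore $x=x'q\in\hA$.
\end{proof}

\subsection{Proof of Theorem A and examples}

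\begin{lem}\label{lem:prop}
A unitary $u\in M$ with $L:=\sum_g|g|\,|\tau(uu_g^*)|<\infty$ has linear propagation.
\end{lem}
\begin{proof}
Let $\ell_r$ be multiplication by $\min(|\cdot|,r)$ on $\ell^2G$. Then $\|[\ell_r,u_g]\|\le|g|$, so $\|[\ell_r,u^n]\|\le nL$. Evaluating at $\delta_1$ gives $r\|u^n-P_ru^n\|_2\le nL$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $u=\exp(ia/\|a\|)$. It generates the same algebra $A$ as $a$, and its spectral measure is absolutely continuous. It belongs to the Banach algebra $\ell^1(G,1+|\cdot|)$, so it has linear propagation by Lemma \ref{lem:prop}. By Theorem D we can take $P=\hA$. This algebra contains $\{a\}'\cap M$ by Theorem B(2), which gives the last assertion.
\end{proof}

\begin{rem}\label{rem:LH}
Let $H<G$ be an infinite maximal amenable subgroup. It has an infinite cyclic normal subgroup $\langle h\rangle$. If $h^\pm\in\partial G$ are the fixed points of $h$, then $H=\{g:gh^+\in\{h^+,h^-\}\}$ \cite[Chapitre 8]{GdH90}. The element $a=u_h+u_h^*$ is central in $LH$ and has the arcsine distribution, so Theorem A applies and $LH\subset P$.

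In fact $P=LH$. Let $v=(u_h^n)_n$, and let $f\in\cB$ be the spectral projection of $\{h^+,h^-\}$. Then $s=l(v)\vee l(v^*)\le f$, and $fxv=E_{LH}(x)v$ for all $x\in M$. For $x\in P$ we have $xv=sxv=fxv$, whence $x\in LH$. This recovers \cite[Theorem A]{BC17}, and the theorem of \cite{ACFI26} for these inclusions.
\end{rem}

\begin{exmp}\label{ex}
Assume that $G$ is non-elementary. By \cite{EF97} there are a homogeneous quasimorphism $f:G\to\mathbb R$ and $g\in G$ with $f(g)=1$. Let $\Delta$ be the defect of $f$, and choose $L$ with $|f(x)|\le L|x|$ for all $x\in G$. Take any self-adjoint $b\in\C G$ and put $w=\exp(ib)$. The sum $S=\sum_x|w_x|e^{L|x|}$ is finite.

Consider $u=wu_g^m$. If $x_1g^m\cdots x_ng^m=1$, then $L\sum|x_i|\ge n(m-2\Delta)$. Hence
\[|\tau(u^n)|\le(Se^{2\Delta-m})^n\qquad(n\ge1).\]
For $m$ large, the spectral measure of $u$ is thus absolutely continuous. By Lemma \ref{lem:prop} and Theorem D, every diffuse subalgebra commuting with $\exp(ib)u_g^m$ has a unique maximal amenable extension in $LG$.
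\end{exmp}

\end{document}
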